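\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand\R{\mathbb{R}}
\newcommand\cS{\mathcal{S}}
\newcommand\cL{\mathcal{L}}
\newcommand\cD{\mathcal{D}}
\newcommand\cA{\mathcal{A}}
\newcommand\cN{\mathcal{N}}
\newcommand\pf[1]{\medskip\noindent{\bf #1.}\ }
\newcommand\epf{\hfill$\Box$\medskip}

\title[Sharp spectral multipliers on planar domains]
{Plancherel estimates, inflection points and sharp spectral multipliers on planar domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L$ be the Dirichlet Laplacian of a smooth bounded planar domain, let $1\le p\le\infty$ and put $\nu=|1/p-1/2|$. We show that the critical order for $L^p$ Bochner--Riesz summability in the class of all such domains is $\max\{2\nu-1/2,\,2\nu/3\}$, and we find the corresponding sharp Sobolev conditions for compactly supported spectral multipliers. Sufficiency follows from the Plancherel method and the spectral cluster estimates of Smith and Sogge. Our main result is necessity, which holds for all $p$ on one simply connected domain with real analytic boundary. We also prove that the analogue of the Carleson--Sj\"olin theorem fails on every smooth domain with an inflection point of finite order, and we obtain lower bounds for manifolds with boundary in all dimensions.
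\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Suppose that $\Omega\subset\R^2$ is a bounded domain with $C^\infty$ boundary. Let $L$ be its Dirichlet Laplacian, with eigenvalues $\lambda_j^2$ and orthonormal eigenfunctions $e_j$. Every bounded function $F$ defines an operator
$$
F(\sqrt L)f=\sum_j F(\lambda_j)\langle f,e_j\rangle e_j
$$
on $L^2(\Omega)$. The basic example is the Bochner--Riesz mean $S_R^\delta=(1-L/R^2)_+^\delta$. The summability problem for eigenfunction expansions asks for the critical index
\begin{equation}\label{e1.1}
\delta_L(p)=\inf\Big\{\delta>0:\ \sup_{R>0}\|S_R^\delta\|_{p\to p}<\infty\Big\}.
\end{equation}
Throughout the paper $\nu=|1/p-1/2|$.

For the Laplacian of the whole plane the critical index is
\begin{equation}\label{e1.2}
\max\{2\nu-1/2,\ 0\},
\end{equation}
by the work of Herz \cite{He} and of Carleson and Sj\"olin \cite{CS}. Transplantation \cite{KST} makes this a lower bound for every domain. On closed surfaces Sogge \cite{So1} proved that \eqref{e1.2} is correct when $\max\{p,p'\}\ge6$, and in the presence of a boundary he proved it for $p=1,\infty$ \cite{So2}. The spectral cluster estimates of Smith and Sogge \cite{SS} extend the latter result to $\max\{p,p'\}\ge8$, see also \cite{COSY}. For the remaining exponents interpolation gives
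\begin{equation}\label{e1.3}
\max\{2\nu-1/2,\ 0\}\le\delta_L(p)\le 2\nu/3,\qquad 8/7<p<8.
\end{equation}
To our knowledge, neither side of \eqref{e1.3} has been improved in the literature for the class of smooth planar domains.

Our starting point is the method of Duong, Ouhabaz and Sikora \cite{DOS} and of Duong, Sikora and Yan \cite{DSY}. In these papers the kernel of a multiplier is estimated only in $L^2$, through a Plancherel condition. One then returns to $L^p$ by H\"older's inequality on the ball where the kernel is concentrated. When the spectrum is discrete the Plancherel condition is a bound for spectral clusters, and this produces the upper bound in \eqref{e1.3}.

At first sight the argument is wasteful. Its first step is sharp because of whispering gallery modes, which at frequency $\lambda$ occupy a boundary layer of width $\lambda^{-2/3}$ \cite{Gr}. Its second step is sharp for functions spread over a set of unit size. A gallery mode $e$ is no obstruction by itself, since $\|e\|_p\|e\|_{p'}\approx\|e\|_2^2$.

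Our purpose is to show that one multiplier can saturate both steps. A gallery wave which reaches an inflection point of the boundary leaves along the tangent ray. If this ray is trapped between dispersing parts of the boundary, the wave attains unit width in time $O(\log\lambda)$. On such a domain
$$
\delta_L(p)=\max\{2\nu-1/2,\ 2\nu/3\}\qquad\text{for all } 1\le p\le\infty .
$$
This closes the gap \eqref{e1.3} for the class of smooth domains, and for the class of real analytic domains. In particular \eqref{e1.2} can fail for $6\le p<8$, where it holds on every closed surface. Moreover, the inflection point alone forces $\delta_L(p)>\nu/6$ for all $p\ne2$.

The pieces of the wave have a history in diffraction theory. The Airy ansatz for gallery waves is classical \cite{BB}. The model equation at an ordinary inflection point is due to Popov \cite{Po}, and Smyshlyaev and Kamotski \cite{SK} proved that its solution turns into a ``searchlight'' beam. We need only a weak form of their result, which we prove directly for inflections of any finite order. Geometric optics between dispersing mirrors was developed by Ikawa \cite{Ik}, and the spreading of wave packets in logarithmic time is familiar in semiclassical analysis. What is new here is the combination of these pieces in one approximate solution and the resulting lower bounds for multipliers. For a different boundary effect, in Strichartz estimates, see \cite{Iv}.

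Section 2 collects facts on spectral clusters and billiards. The main results are stated in Section 3 and proved in Section 4, apart from the construction of the wave, which occupies Section 5. Section 6 gives applications to analytic domains, to non-convex domains and to manifolds of higher dimension.

\section{Spectral clusters and billiard trajectories}

The letters $C,c$ denote positive constants which do not depend on the frequency or on the number of reflections. We write $\hat f(\xi)=\int e^{-it\xi}f(t)dt$, and $W^q_s$ is the $L^q$ Sobolev space of order $s$ on $\R$.

\medskip
\noindent{\bf Spectral clusters.}
We use the theorem of Smith and Sogge \cite{SS} in its dual form.

\begin{theorem}\label{th2.1}
If $1\le p\le 8/7$ and $l\ge0$, then
$$
\|\mathbf 1_{[l,l+1)}(\sqrt L)\|_{p\to2}\le C(1+l)^{2\nu-1/2}.
$$
\end{theorem}

Let $H$ be an even Schwartz function with $\operatorname{supp}\hat H\subset[-r,r]$. By finite propagation speed, the kernel of $H(\sqrt L)$ is supported in $\{|X-Y|\le r\}$. Cutting the plane into squares of side $r$ and using H\"older's inequality, one gets
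\begin{equation}\label{e2.1}
\|H(\sqrt L)\|_{p\to p}\le C\min\{1,r\}^{2\nu}\|H(\sqrt L)\|_{p\to2},\qquad 1\le p\le2 .
\end{equation}

\medskip
\noindent{\bf Inflection points.}
Let $\kappa$ be the curvature of $\partial\Omega$, with the sign which makes it positive for a disc. We call $O\in\partial\Omega$ an {\it inflection point of order} $k$ if $k$ is odd and $\kappa$ has a zero of order exactly $k$ at $O$. Let $\gamma(x)$ be an arc length parametrisation with $\gamma(0)=O$, and let $\mathbf n(x)$ be the inner normal. Similarities of the plane do not affect our problem. After choosing the direction of $\gamma$ we may therefore assume that
\begin{equation}\label{e2.2}
O=0,\quad \gamma'(0)=(1,0),\quad \mathbf n(0)=(0,1),\quad \kappa(x)=-x^k+O(x^{k+1}).
\end{equation}
Near $O$ the domain is then $\{X_2>-h(X_1)+O(X_1^{k+3})\}$, where
$$
h(x)=\frac{x^{k+2}}{(k+1)(k+2)} .
$$
Thus the ray from $O$ in the direction $(1,0)$ enters $\Omega$. Let $\Gamma(t)$ be the unit speed billiard trajectory which starts along this ray. Let $0=t_0<t_1<\cdots$ be the times at which it meets $\partial\Omega$, and put $\Gamma_j=\Gamma([t_j,t_{j+1}])$ and $d_j=t_{j+1}-t_j$.

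We say that $O$ satisfies the {\it trapping condition} $(T)$ if $\Gamma$ exists for all $t\ge0$, all its reflections are transversal, and for some $c_0>0$
$$
\begin{gathered}
\kappa(\Gamma(t_j))\le-c_0\quad\text{for } j\ge1,\\
\operatorname{dist}(\Gamma(t),\partial\Omega)\ge c_0\min_j|t-t_j|\quad\text{for } t\ge t_1/2.
\end{gathered}
\leqno{(T)}
$$
In this case the angles $\vartheta_j\in(0,\pi/2]$ between $\Gamma$ and $\partial\Omega$ at the times $t_j$, $j\ge1$, are bounded below, and $d_j\approx1$.

The next lemma describes the rays from $O$ which stay near $\Gamma$. Estimates of this kind are standard for dispersing billiards \cite{CM,Ik}. Let $(r_0,\alpha_0)$ be polar coordinates centred at $O$, and let $E_0=1$.

\begin{lemma}\label{le2.2}
Assume $(T)$. There are $\varepsilon>0$, $\Lambda>1$, numbers $E_j$ with $\Lambda\le E_{j+1}/E_j\le C$, and smooth real functions $r_j,\alpha_j$ on the $\varepsilon$-neighbourhood $\cN_j$ of $\Gamma_j$, such that for $j\ge1$:

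{\rm (i)} $|\nabla r_j|=1$, $\nabla r_j\cdot\nabla\alpha_j=0$, and $r_j(\Gamma(t))=t$ for $t_j\le t\le t_{j+1}$.

{\rm (ii)} $E_j\alpha_j$ is bounded in $C^3(\cN_j)$ and $E_j|\nabla\alpha_j|\approx1$. Also $E_j|\alpha_j|$ is comparable to the distance from the line containing $\Gamma_j$.

{\rm (iii)} On $\partial\Omega\cap B(\Gamma(t_j),\varepsilon)$ one has $r_j=r_{j-1}$, $\alpha_j=\alpha_{j-1}$ and $|\nabla\alpha_j|=|\nabla\alpha_{j-1}|$.
\end{lemma}

\pf{Proof}
Take Cartesian coordinates $(\xi_1,\xi_2)$ centred at the midpoint of $\Gamma_j$, with the first axis in the direction of motion and with orientation $(-1)^j$. Write $(a,b)$ for the line $\xi_2=a+b\xi_1$. Reflection near $\Gamma(t_{j+1})$ defines a map $B_j$ from the $j$th to the $(j+1)$st line coordinates. These maps fix $0$ and are bounded in $C^\infty$ on a fixed disc about $0$. The mirror equation gives
\begin{equation}\label{e2.3}
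DB_j(0)=\begin{pmatrix}1&d_{j+1}/2\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\ m_j&1\end{pmatrix}
\begin{pmatrix}1&d_j/2\\0&1\end{pmatrix},
\end{equation}
where $m_j=2|\kappa(\Gamma(t_{j+1}))|/\sin\vartheta_{j+1}\approx1$. Hence on a smaller fixed disc the entries $b_{il}$ of $DB_j$ lie in $[c,C]$, and $b_{11}\ge\Lambda$ and $0<\det DB_j\le\Lambda$ for some $\Lambda>1$.

The lines through $O$ form the graph of $f_0(a)=2a/d_0$. Fix a small interval $I$ centred at $0$. Given $f_j$ on $I$ with $f_j(0)=0$ and $0\le f_j'\le\max\{C/c,2/d_0\}$, define $Q_j$ and $f_{j+1}$ by
$$
B_j(a,f_j(a))=\big(Q_j(a),f_{j+1}(Q_j(a))\big).
$$
Then
$$
Q_j'=b_{11}+b_{12}f_j'\ge\Lambda,\qquad
f_{j+1}'\circ Q_j=\frac{b_{21}+b_{22}f_j'}{b_{11}+b_{12}f_j'}\in[0,C/c].
$$
So $f_{j+1}$ is defined on $I$ and the construction continues. For $i\ge2$, differentiation shows that $f^{(i)}_{j+1}\circ Q_j$ equals $(\det DB_j)(Q_j')^{-i-1}f_j^{(i)}$ plus terms which contain only lower derivatives of $f_j$ and $f_{j+1}$. By induction on $i$,
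$$
\|f^{(i)}_{j+1}\|_\infty\le\Lambda^{-i}\|f_j^{(i)}\|_\infty+C_i .
$$
Thus the $f_j$ and $Q_j$ are bounded in $C^\infty(I)$.

The line $(a,f_j(a))$ left $O$ at the angle $\beta_j(a)$, where $\beta_0=\arctan f_0$ and $\beta_{j+1}=\beta_j\circ Q_j^{-1}$. Put $E_j=Q_0'(0)\cdots Q'_{j-1}(0)$. We have
$$
\log\beta_{j+1}'=(\log\beta_j')\circ Q_j^{-1}+\log (Q_j^{-1})',
$$
and $Q_j^{-1}$ contracts by the factor $\Lambda^{-1}$. So the first two derivatives of $\log\beta_j'$ are bounded. It follows that $E_j\beta_j'\approx1$ and that $E_j\beta_j$ is bounded in $C^3(I)$.

By \eqref{e2.3},
$$
\big(1-f'_{j+1}(0)d_{j+1}/2\big)Q_j'(0)=1+f_j'(0)d_j/2\ge1.
$$
Hence $1+f_j'(0)\xi_1\ge c$ on $\Gamma_j$ for $j\ge1$. Therefore the lines $(a,f_j(a))$ with small $a$ foliate $\cN_j$ if $\varepsilon$ is small, and $(\xi_1,a)$ are coordinates there with uniform bounds. Setting $\alpha_j=\beta_j(a)$ gives (ii). The unit direction field of a foliation by lines has zero curl. Its potential $r_j$, suitably normalised, satisfies (i).

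On the mirror $\alpha_j=\alpha_{j-1}$ by construction. The incident and reflected rays make equal angles with the mirror. Comparing tangential derivatives therefore gives the other two identities in (iii).
\epf

\section{Sharp spectral multiplier theorems on planar domains}

For $1\le p\le\infty$ and $2\le q\le\infty$, let $s_L(p,q)$ be the infimum of all $s>0$ such that
\begin{equation}\label{e3.1}
\sup_{R>0}\|F(\sqrt L/R)\|_{p\to p}\le C\|F\|_{W^q_s}
\end{equation}
for all even continuous $F$ supported in $[-2,2]$. Put
$$
\delta(p)=\max\Big\{2\nu-\frac12,\ \frac{2\nu}3\Big\},\qquad
s(p,q)=\max\Big\{2\nu,\ \frac{2\nu}{3}+\frac1q\Big\}.
$$
The first theorem records what the Plancherel method gives. It is known in substance, see \cite{COSY,DOS,SS,So2}, and we include its short proof.

\begin{theorem}\label{th3.1}
For every smooth bounded planar domain one has $\delta_L(p)\le\delta(p)$ and $s_L(p,q)\le s(p,q)$.
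\end{theorem}

The next two theorems are our main results.

\begin{theorem}\label{th3.2}
Suppose that $\partial\Omega$ has an inflection point of finite order which satisfies $(T)$. Then for all $1\le p\le\infty$ and $2\le q\le\infty$,
$$
\delta_L(p)=\delta(p),\qquad s_L(p,q)=s(p,q).
$$
\end{theorem}

\begin{theorem}\label{th3.3}
Suppose that $\partial\Omega$ has an inflection point of order $k$. Then for all $1\le p\le\infty$ and $2\le q\le\infty$,
$$
\delta_L(p)\ge\frac{k+3}{6k+9}\,\nu,\qquad s_L(p,q)\ge\frac{k+3}{6k+9}\,\nu+\frac1q .
$$
\end{theorem}

\begin{cor}\label{cor3.4}
Let $1\le p<\infty$.

{\rm (a)} If $\delta>\delta(p)$, then $S_R^\delta f\to f$ in $L^p(\Omega)$ for every smooth bounded planar domain $\Omega$ and every $f\in L^p(\Omega)$.

{\rm (b)} There is a bounded simply connected domain $\Omega$ with real analytic boundary, independent of $p$, with the following property. If $0<\delta<\delta(p)$, then $\sup_R\|S_R^\delta f\|_p=\infty$ for some $f\in L^p(\Omega)$.
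\end{cor}

\pf{Proof}
Part (a) follows from Theorem \ref{th3.1}, because the eigenfunctions span a dense subspace of $L^p(\Omega)$. Part (b) follows from Theorem \ref{th3.2}, Proposition \ref{prop6.1} below and the uniform boundedness principle.
\epf

\noindent{\bf Remarks.}

1) The multipliers used for the lower bounds on $s_L(p,q)$ are supported in $\{1/2\le|\xi|\le2\}$. These bounds therefore also apply to H\"ormander-type theorems stated with scale invariant local $W^q_s$ norms, as in \cite{DOS,DSY}.

2) Theorem \ref{th3.3} makes no assumption on the billiard flow. For an ordinary inflection point, that is $k=1$, it gives $\delta_L(p)\ge4\nu/15$.

3) The proof of Theorem \ref{th3.2} loses powers of $\log\lambda$. We do not decide what happens at $\delta=2\nu/3$ when $8/7<p<8$.

\section{Proofs of Theorems \ref{th3.1}, \ref{th3.2} and \ref{th3.3}}

By duality we may assume that $1\le p\le2$.

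\pf{Proof of Theorem \ref{th3.1}}
Since $F(\sqrt L/R)=0$ for small $R$, we may assume $R\ge c$. Choose even Schwartz functions $\Psi$ and $\phi$ with Fourier transforms supported in $[-2,2]$, such that $\Psi\ne0$ on $[-3,3]$ and $\hat\phi=1$ on $[-1,1]$. For even $G\in L^q(\R)$ and $j\ge0$ put $H=\Psi\cdot\big(G*2^j\phi(2^j\cdot)\big)$. We claim that
\begin{equation}\label{e4.1}
\|H(\sqrt L/R)\|_{p\to p}\le C2^{js(p,q)}\|G\|_q .
\end{equation}
For $p=2$ this is Young's inequality.

Let $p\le8/7$, so that $1/2\le4\nu-1\le1$. Put $K=2^{j+2}$ and $H_1=(1+\xi^2)H$. Then $\hat H$ and $\hat H_1$ are supported in $[-K,K]$, and $\|H_1\|_2\le C\|G\|_q$. Orthogonality and Theorem \ref{th2.1} give the Plancherel estimate
\begin{align*}
\|H(\sqrt L/R)\|^2_{p\to2}
&\le CR^{4\nu-1}\sum_{l\ge0}\ \sup_{[l/R,(l+1)/R]}|H_1|^2\\
&\le CR^{4\nu-1}\int\big(R|H_1|^2+2|H_1H_1'|\big)\\
&\le CR^{4\nu-1}(R+K)\|G\|_q^2 .
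\end{align*}
By \eqref{e2.1}, the left side of \eqref{e4.1} is at most
$$
C\min\{R,K\}^{2\nu}(1+K/R)^{1/2}\|G\|_q\le CK^{2\nu}\|G\|_q .
$$

Thus \eqref{e4.1} holds when $(\nu,1/q)$ is one of the points
$$
(0,\tfrac12),\quad(0,0),\quad(\tfrac38,\tfrac12),\quad(\tfrac12,\tfrac12),\quad(\tfrac12,0).
$$
The function $s(p,q)$ is affine in $(\nu,1/q)$ on the convex hull of the first three points, and on that of the last four. Bilinear interpolation proves \eqref{e4.1} in general.

Now let $s>s(p,q)$. A Littlewood--Paley decomposition gives $F/\Psi=\sum_{j\ge0}G_j$, where $G_j$ is even, $\operatorname{supp}\hat G_j\subset[-2^j,2^j]$ and $\|G_j\|_q\le C2^{-js}\|F\|_{W^q_s}$. Summing \eqref{e4.1} proves \eqref{e3.1}. Finally $(1-\xi^2)_+^\delta\in W^2_s$ for $s<\delta+1/2$, and $s(p,2)=\delta(p)+1/2$.
\epf

For the lower bounds we use the operators
$$
A_\lambda=\frac{L-\lambda^2}{2\lambda}.
$$
The next lemma holds for any non-negative self-adjoint operator $L$ on an $L^2$ space.

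\begin{lemma}\label{le4.1}
Suppose that for a sequence $\lambda\to\infty$ there are $0\le T\le C\log\lambda$ and functions $f^\pm$ such that
$$
\|A_\lambda f^-\|_2+\|f^+\|_2\le C,\qquad |\langle e^{-iTA_\lambda}f^-,f^+\rangle|\ge c,
$$
and $\|f^-\|_p\|f^+\|_{p'}\le C\lambda^{-\beta}$. Then $\delta_L(p)\ge\beta$ and $s_L(p,q)\ge\beta+1/q$.
\end{lemma}

\pf{Proof}
Take $\varphi\in C_c^\infty(\R)$ with $0\le\varphi\le1$ and $\varphi=1$ on $[-K,K]$. Then $\|f^--\varphi(A_\lambda)f^-\|_2\le C/K$. Fix $K$ large and put $m(\xi)=\varphi(\xi)e^{-iT\xi}$. Then $|\langle m(A_\lambda)f^-,f^+\rangle|\ge c/2$, so
\begin{equation}\label{e4.2}
\|m(A_\lambda)\|_{p\to p}\ge c\lambda^\beta .
\end{equation}
We have $m(A_\lambda)=F(\sqrt L/\lambda)$ with $F(\xi)=m(\lambda(\xi^2-1)/2)$. This function is supported within $O(\lambda^{-1})$ of $\pm1$, and $|F^{(i)}|\le C_i(\lambda\log\lambda)^i$. Hence $\|F\|_{W^q_s}\le C_\epsilon\lambda^{s-1/q+\epsilon}$ for every $\epsilon>0$. This proves the bound for $s_L(p,q)$.

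Next fix $\delta>0$ and an integer $l>\delta+1$, and let
$$
\tilde m(x)=\int_x^\infty(\xi-x)^{l-\delta-2}m^{(l)}(\xi)\,d\xi .
$$
By the beta integral, $m(\xi)=c_{\delta,l}\int\tilde m(x)(x-\xi)_+^\delta dx$. The function $\tilde m$ vanishes for $x\ge C$. Integration by parts gives $|\tilde m(x)|\le C(1+T)^l(1+|x|)^{-\delta-2}$. Moreover $(x-A_\lambda)_+^\delta=(R^2/2\lambda)^\delta S_R^\delta$ if $R^2=\lambda^2+2\lambda x>0$, and this operator is zero otherwise. Therefore
$$
\|m(A_\lambda)\|_{p\to p}\le C\lambda^\delta(1+T)^l\sup_R\|S_R^\delta\|_{p\to p}.
$$
Comparison with \eqref{e4.2} completes the proof.
\epf

The functions $f^\pm$ come from the following proposition, which is proved in Section 5.

\begin{prop}\label{prop4.2}
Let $O$ be an inflection point of order $k$ and put $\theta=\lambda^{-(k+1)/(2k+3)}$. There is $\varepsilon_1>0$ such that the following holds for all large $\lambda$. Suppose either that $N=0$, or that $(T)$ holds and $\theta E_N\le\varepsilon_1$. Then there are $\lambda'=\lambda+O(\lambda^{1/3})$, a positive $T=t_N+O(1)$ and functions $f^\pm$ such that
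$$
\|A_{\lambda'}f^-\|_2\le C,\qquad|\langle e^{-iTA_{\lambda'}}f^-,f^+\rangle|\ge c,
$$
and, for all $1\le p\le2$,
$$
\|f^-\|_p\le C\lambda^{-2\nu/3},\qquad\|f^+\|_{p'}\le C(\theta E_N)^{-\nu}.
$$
The constants do not depend on $\lambda$ or $N$.
\end{prop}

Since $E_N\ge\Lambda^N$, both $N$ and $t_N$ are $O(\log\lambda)$.

\pf{Proof of Theorem \ref{th3.3}}
Take $N=0$ and apply Lemma \ref{le4.1} with
$$
\beta=\Big(\frac23-\frac{k+1}{2k+3}\Big)\nu=\frac{k+3}{6k+9}\,\nu .
$$
\epf

\pf{Proof of Theorem \ref{th3.2}}
Let $N$ be the largest integer with $\theta E_N\le\varepsilon_1$. Then $\theta E_N\ge c$, because $E_{N+1}\le CE_N$. Lemma \ref{le4.1} gives $\delta_L(p)\ge2\nu/3$ and $s_L(p,q)\ge2\nu/3+1/q$.

It remains to recall the Euclidean lower bounds. Fix $X_0\in\Omega$ and let $L_R$ be the Dirichlet Laplacian of $R(\Omega-X_0)$. The operators $F(\sqrt{L_R})$ and $F(\sqrt L/R)$ have the same norm on $L^p$. For $f\in C_c^\infty(\R^2)$ and even $F\in C_0(\R)$ one has $F(\sqrt{L_R})f\to F(\sqrt{-\Delta})f$ in $L^2$ as $R\to\infty$. This follows from finite propagation speed if $\hat F\in C_c^\infty$, and by uniform approximation in general. By Fatou's lemma, bounds which are uniform in $R$ pass to $\R^2$.

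On $\R^2$ the Bochner--Riesz means require $\delta>2\nu-1/2$ \cite{He}. If $\eta\ne0$ is an even smooth function supported in $\{1/2\le|\xi|\le2\}$, then by stationary phase the multiplier $\eta(\xi)e^{it\xi^2}$ has norm at least $ct^{2\nu}$ on $L^p(\R^2)$. This forces $s\ge2\nu$. Theorem \ref{th3.1} now gives the result.
\epf

\section{A wave passing through an inflection point}

In this section we prove Proposition \ref{prop4.2}. Norms without a subscript are $L^2$ norms in one variable. They are taken over $(0,\infty)$ when that variable is $y$ or $z$.

We begin with the model problem at $O$, for which see \cite{Po,SK}. Put
$$
\cL=i\partial_\tau+\tfrac12\partial_z^2+\tau^kz,\qquad
J=J(\tau)=z+\frac{\tau^{k+2}}{k+2}+i\tau\partial_z .
$$
A direct computation shows that $\cL$ and $J$ commute. Let $\cD$ be the space of all $f\in H^2(0,\infty)$ with $f(0)=0$ and $z^2f\in L^2$. We norm it by $\|Mf\|$, where $M=-\partial_z^2+z^2$. Odd extension identifies $\cD$ with the odd functions in the domain of the harmonic oscillator. So $\|Mf\|$ controls $\|z^a\partial_z^bf\|$ for $a+b\le2$.

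\begin{lemma}\label{le5.1}
Let $\psi_0\in\cD$ and $T_1,T_2,\eta>0$. There is $\psi\in C_c^\infty(\R^2)$, odd in $z$, such that
$$
\|\psi(-T_1)-\psi_0\|\le\eta,\qquad\int_{-T_1}^{T_2}\|\cL\psi(\tau)\|\,d\tau\le\eta,
$$
and $\|J\psi(T_2)\|\le\|J(-T_1)\psi_0\|+1$.
\end{lemma}

\pf{Proof}
Let $V_n(z)=n\arctan(z/n)$. Multiplication by $V_n$ is bounded on $\cD$, and the free Dirichlet Schr\"odinger group is strongly continuous on $\cD$. Hence the problem
$$
\big(i\partial_\tau+\tfrac12\partial_z^2+\tau^kV_n\big)\psi_n=0,\qquad\psi_n(-T_1)=\psi_0
$$
has a solution in $C(\R;\cD)\cap C^1(\R;L^2)$. The function $M\psi_n$ is a mild solution of the same equation with right side
$$
(1+2z\partial_z)\psi_n+\tau^k(V_n''+2V_n'\partial_z)\psi_n .
$$
One checks this in distributions after odd extension; no mass appears at $z=0$ since $V_n\psi_n\in\cD$. The potential is real and $V_n',V_n''$ are uniformly bounded. By Gronwall's inequality, $\psi_n$ is bounded in $\cD$ on $[-T_1,T_2]$, uniformly in $n$. As $|z-V_n|\le z^2/n$, we get $\|\cL\psi_n\|\le C/n$ there.

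Now mollify and cut off the odd extensions. We obtain odd functions $\psi\in C_c^\infty(\R^2)$ which stay bounded in $\cD$ on $[-T_1,T_2]$, while $\sup_{[-T_1,T_2]}\|\cL\psi\|$ and $\|M(\psi(-T_1)-\psi_0)\|$ are as small as we wish.

For such a function $\psi=\psi_{zz}=\cL\psi=0$ at $z=0$. So $\phi=J\psi$ satisfies $\phi=i\tau\psi_z$ and $\phi_z=\tau^{k+2}\psi_z/(k+2)$ there. From $\cL\phi=J\cL\psi$ and integration by parts,
\begin{align*}
\frac{d}{d\tau}\|\phi\|^2
&=\operatorname{Im}(\bar\phi\phi_z)(\tau,0)+2\operatorname{Im}\langle\cL\psi,J^2\psi\rangle\\
&=-\frac{\tau^{k+3}}{k+2}|\psi_z(\tau,0)|^2+2\operatorname{Im}\langle\cL\psi,J^2\psi\rangle .
\end{align*}
The first term is non-positive because $k$ is odd. The second is arbitrarily small because $\|J^2\psi\|\le C\|M\psi\|$. The lemma follows by integration.
\epf

\pf{Proof of Proposition \ref{prop4.2}}
Put
$$
\ell=\lambda^{-1/(2k+3)},\qquad\rho=\lambda^{-1/3},\qquad\eta=1/100 .
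$$
Then $\theta=\ell^{k+1}$, $\lambda\ell\theta^2=1$, $\rho=o(\ell)$ and $\lambda^{-3/5}\le\ell\theta\le\lambda^{-1/2}$. Fix a real $\chi\in C_c^\infty(-1,1)$ with $\|\chi\|=1$, and let $\chi_\rho(t)=\rho^{-1/2}\chi(t/\rho)$. Write $A=A_\lambda$ and
$$
\cS=i\partial_t+\frac{\Delta+\lambda^2}{2\lambda}.
$$
On smooth functions which vanish on $\partial\Omega$ we have $\cS=i\partial_t-A$.

Fix a small $x_0>0$ such that $\kappa(x)\approx|x|^k$ on $[-x_0,0]$. Put $t^-=-x_0/2$ and $t^+=(t_N+t_{N+1})/2$. Fix $\varepsilon_0>0$ which is small compared with $x_0$ and with the lengths $d_j$ in use. In Steps 1--3 we define $U(t)\in C^\infty(\overline\Omega)$, vanishing on $\partial\Omega$, for $t^--\varepsilon_0\le t\le t^++\varepsilon_0$. It is smooth in $t$ except for two jumps. We shall bound these jumps and $\int\|\cS U\|_2\,dt$.

Near $O$ we use the coordinates $X=\gamma(x)+y\mathbf n(x)$. With $\mathfrak g=1-\kappa y$, the area element is $\mathfrak g\,dx\,dy$ and
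$$
\Delta=\mathfrak g^{-2}\partial_x^2+\kappa'y\,\mathfrak g^{-3}\partial_x+\partial_y^2-\kappa\,\mathfrak g^{-1}\partial_y .
$$
In the first two steps $U$ has the form
\begin{equation}\label{e5.1}
U=e^{i\lambda x}v,\qquad v=\chi_\rho(t-x)w(x,y).
\end{equation}
Then $2\lambda e^{-i\lambda x}\cS U=\chi_\rho(t-x)Pw+\mathcal Rv$, where
\begin{gather*}
P=2i\lambda\partial_x+\partial_y^2-2\lambda^2\kappa y,\\
|\mathcal Rv|\le C\big(\lambda^2\kappa^2y^2|v|+\lambda y|v|+\lambda y|v_x|+|v_{xx}|+|v_y|\big).
\end{gather*}
Suppose that, uniformly in $x$, for $a\le1$ and $b\le2$,
\begin{equation}\label{e5.2}
\|y^a\partial_x^bw\|\le C\lambda^{b/3-a/2},\qquad\|w_y\|+\lambda^2\kappa^2\|y^2w\|\le C\lambda^{2/3}.
\end{equation}
A derivative of $\chi_\rho$ also costs $\lambda^{1/3}$, so $\|\mathcal Rv\|_2\le C\lambda^{5/6}$. Thus
\begin{equation}\label{e5.3}
\|\cS U(t)\|_2\le(2\lambda)^{-1}\|\chi_\rho(t-x)Pw\|_2+C\lambda^{-1/6}.
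\end{equation}

\medskip
\noindent{\it Step 1. The gallery wave, $t\le-T_1\ell$.}
Here $T_1\ge2$ is a constant to be chosen. Let $-z_0$ be the first zero of the Airy function, and let $\cA(z)$ be the positive multiple of $\operatorname{Ai}(z-z_0)$ with $\|\cA\|=1$. For $-x_0\le x\le-\ell$ put $\sigma=(2\lambda^2\kappa)^{-1/3}$ and
$$
w=\sigma^{-1/2}\cA\Big(\frac y\sigma\Big)
\exp\Big(\frac{i\lambda\sigma'y^2}{2\sigma}-\frac{iz_0}{2\lambda}\int_{-T_1\ell}^x\sigma^{-2}\Big).
$$
Since $\cA''=(z-z_0)\cA$, differentiation gives
\begin{equation}\label{e5.4}
Pw=-\lambda^2\frac{\sigma''}{\sigma}\,y^2w .
\end{equation}
In this range
$$
\sigma\approx\lambda^{-2/3}|x|^{-k/3}\le C\ell\theta,\qquad|\sigma^{(i)}|\le C_i\sigma|x|^{-i},\qquad\lambda\sigma^2\le C|x|.
$$
Up to polynomials in $y/\sigma$, each $x$ derivative of $w$ therefore costs $C|x|^{-1}+C(\lambda\sigma^2)^{-1}\le C\lambda^{1/3}$. A $y$ derivative costs $C\sigma^{-1}\le C\lambda^{2/3}$. Also $\lambda^2\kappa^2\sigma^2\le C\lambda^{2/3}$. This proves \eqref{e5.2}.

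We multiply $w$ by a fixed cut-off in $y$, so that it is supported in the coordinate patch. As $\cA$ decays exponentially, the resulting errors are $O(\lambda^{-\infty})$. We have $\|U(t)\|_2=1+o(1)$. By \eqref{e5.3} and \eqref{e5.4},
$$
\|\cS U(t)\|_2\le C\lambda^{-1/3}|t|^{-2-2k/3}+C\lambda^{-1/6},
$$
with $C$ independent of $T_1$. The integral of the first term over $t\le-T_1\ell$ is at most $CT_1^{-(2k+3)/3}$. We fix $T_1$ so that this is at most $\eta$.

\medskip
\noindent{\it Step 2. The inflection point, $-T_1\ell\le t\le T_2\ell$.}
Write $x=\ell\tau$ and $y=\ell\theta z$. By \eqref{e2.2}, the function $(\ell\theta)^{1/2}w$ of Step 1 converges in $L^2(dz)$, uniformly for $|\tau+T_1|\le\rho/\ell$, to
$$
\psi_0(z)=\sigma_0^{-1/2}\cA(z/\sigma_0)\,e^{ikz^2/(6T_1)},\qquad\sigma_0=(2T_1^k)^{-1/3}.
$$
This function belongs to $\cD$. Put
$$
B=\|J(-T_1)\psi_0\|+1,\qquad T_2=B^2/\eta^2,
$$
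and let $\psi$ be given by Lemma \ref{le5.1}. None of these objects depends on $\lambda$ or $N$.

Define $U$ by \eqref{e5.1} with $w=(\ell\theta)^{-1/2}\psi(\tau,z)$. The jump of $U$ at $t=-T_1\ell$ has norm at most $\eta+o(1)$. The bounds \eqref{e5.2} hold because $\ell^{-1}\le\lambda^{1/5}$, $\lambda^{-3/5}\le\ell\theta\le\lambda^{-1/2}$ and $\lambda^2\ell^{2k}(\ell\theta)^2=\ell^{-2}$. Furthermore
$$
(2\lambda)^{-1}\|Pw\|\le\ell^{-1}\|\cL\psi(\tau)\|+C .
$$
By \eqref{e5.3} and $\rho=o(\ell)$, the integral of $\|\cS U\|_2$ over this step is at most $\eta+o(1)$.

\medskip
\noindent{\it Step 3. The beam, $t\ge T_2\ell$.}
We first pass to polar coordinates. Let $(\tau,z)$ range over a compact subset of $\{\tau>0\}$. The angle between $\gamma'(x)$ and $(1,0)$ is $-\theta(h'(\tau)+O(\ell))$. Hence
\begin{align*}
X_1&=x+\lambda^{-1}\Big(zh'(\tau)-\frac12\int_0^\tau (h')^2+O(\ell)\Big),\\
X_2&=\ell\theta\big(z-h(\tau)+O(\ell)\big).
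\end{align*}
It follows that
\begin{equation}\label{e5.5}
\lambda(r_0-x)=\Theta(\tau,z)+O(\ell),\qquad\frac{\alpha_0}{\theta}=\frac{z-h(\tau)}{\tau}+O(\ell),
\end{equation}
where
$$
\Theta=\frac{(z-h(\tau))^2}{2\tau}+zh'(\tau)-\frac12\int_0^\tau(h')^2 .
$$
Define $G$ on $\R$ by
$$
\mathbf 1_{z>0}\,\psi(T_2,z)=T_2^{-1/2}e^{i\Theta(T_2,z)}\,G\Big(\frac{z-h(T_2)}{T_2}\Big).
$$
Then $G\in H^1(\R)$ has compact support. Since $\tau\Theta_z=z+\tau^{k+2}/(k+2)$, we have $\|G'\|=\|J\psi(T_2)\|\le B$.

Let $g$ be the convolution of $G$ with a smooth probability density which has compact support in $(0,\eta/B)$ and total variation at most $4B/\eta$. Then
\begin{equation}\label{e5.6}
\begin{gathered}
\|g-G\|\le\eta,\qquad\|g''\|\le4B^2/\eta=4\eta T_2,\\
g\in C_c^\infty\big(-h(T_2)/T_2,\ \infty\big).
\end{gathered}
\end{equation}
With the functions of Lemma \ref{le2.2} we put
$$
a_j=\theta^{-1/2}g(\alpha_j/\theta)|\nabla\alpha_j|^{1/2},\qquad
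U_j=\chi_\rho(t-r_j)e^{i\lambda r_j}a_j,
$$
and $U=\sum_{j=0}^N(-1)^jU_j$. Here $U_j$ is defined near $\Gamma_j$ and is extended by zero. We have $a_0=(\theta r_0)^{-1/2}g(\alpha_0/\theta)$. By \eqref{e5.5} and \eqref{e5.6}, the jump of $U$ at $t=T_2\ell$ has norm at most $\eta+o(1)$.

Let us check the boundary condition. Just after $O$ the boundary is a curve $\alpha_0=-r_0^{-1}h(r_0)(1+O(r_0))$, along which $\alpha_0$ decreases. At $r_0=T_2\ell-\rho$ this angle equals $-\theta(h(T_2)/T_2+o(1))$. By the support condition in \eqref{e5.6}, $U_0$ vanishes near this curve for large $\lambda$. So $U_0$ can meet $\partial\Omega$ only near $\Gamma(t_1)$.

For $1\le j\le N$, Lemma \ref{le2.2}(ii) shows that $a_j$ is supported within distance $C\theta E_j\le C\varepsilon_1$ of the line containing $\Gamma_j$. Fix $\varepsilon_1$ small. By $(T)$, the extension of $U_j$ by zero is then smooth on $\overline\Omega$, and it meets $\partial\Omega$ only within $O(\varepsilon_1)$ of the ends of $\Gamma_j$. The traces of $U_{j-1}$ and $U_j$ near $\Gamma(t_j)$ cancel in the sum, by Lemma \ref{le2.2}(iii). The term $U_N$ does not reach the far end of $\Gamma_N$ for $t\le t^++\varepsilon_0$. Hence $U=0$ on $\partial\Omega$. For $|t-t^+|\le\varepsilon_0$ only the term $U_N$ is present.

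The field $|\nabla\alpha_j|\nabla r_j$ is $\nabla\alpha_j$ rotated by a right angle, so its divergence is zero. Therefore $2\nabla r_j\cdot\nabla a_j+a_j\Delta r_j=0$, and
$$
2\lambda\,\cS U_j=e^{i\lambda r_j}\big(\chi_\rho(t-r_j)\Delta a_j+\chi_\rho''(t-r_j)a_j\big).
$$
The area element is $dr_j\,d\alpha_j/|\nabla\alpha_j|$. So the second term on the right has $L^2$ norm at most $C\rho^{-2}=C\lambda^{2/3}$. For $j\ge1$, Lemma \ref{le2.2}(ii) gives $|\Delta a_j|\le C(\theta E_j)^{-5/2}$. The first term then has norm at most $C\theta^{-2}=C\lambda\ell$. Each $U_j$ is non-zero only for a bounded time. These terms therefore contribute
$$
O\big((\lambda^{-1/3}+\ell)\log\lambda\big)=o(1)
$$
to $\int\|\cS U\|_2\,dt$. Finally
$$
\Delta a_0=(\theta r_0)^{-1/2}r_0^{-2}\big(\theta^{-2}g''+g/4\big)(\alpha_0/\theta).
$$
The contribution of this term is at most
$$
\frac{\theta^{-2}\|g''\|+\|g\|}{2\lambda}\int_{T_2\ell}^\infty\frac{dt}{(t-\rho)^2}
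=\frac{\|g''\|}{2T_2}+o(1)\le2\eta+o(1).
$$

\medskip
\noindent{\it Step 4. Selection of a frequency.}
The two jumps and $\int\|\cS U\|_2\,dt$ add up to at most $6\eta+o(1)$. By Duhamel's formula, for large $\lambda$ there is $u(t)=e^{-itA}u_0$ with $\|u_0\|_2=1$ and
\begin{equation}\label{e5.7}
\|U(t)-u(t)\|_2\le1/10,\qquad t^--\varepsilon_0\le t\le t^++\varepsilon_0 .
\end{equation}
For $|t-t^\pm|\le\varepsilon_0$ we can write $U(t)=\chi_\rho(t-r^\pm)W^\pm$. Here $r^-=x$, $r^+=r_N$, and $W^\pm$ is independent of $t$ and supported in $\{|r^\pm-t^\pm|\le2\varepsilon_0\}$. On the support of $W^-$ we have $\sigma\approx\lambda^{-2/3}$. The function $W^+$ is $O((\theta E_N)^{-1/2})$, and its support has area $O(\theta E_N)$. Hence
\begin{equation}\label{e5.8}
\|W^-\|_p\le C\lambda^{-2\nu/3},\qquad\|W^+\|_{p'}\le C(\theta E_N)^{-\nu},\qquad1\le p\le2 .
\end{equation}

Fix $\zeta\in C_c^\infty(-\varepsilon_0,\varepsilon_0)$ with $2\pi\|\zeta\|^2=1$. For $\mu\in\R$ put
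$$
U_\mu^\pm=\int\zeta(t)e^{i\mu t}U(t^\pm+t)\,dt,
$$
and define $u_\mu^\pm$ in the same way. A direct estimate and one integration by parts give the pointwise bound
\begin{equation}\label{e5.9}
|U_\mu^\pm|\le C\rho^{1/2}(1+\rho|\mu|)^{-1}|W^\pm| .
\end{equation}
Let $T_0=t^+-t^-$, so that $e^{-iT_0A}u_\mu^-=u_\mu^+$. By Plancherel's theorem and \eqref{e5.7},
$$
\int\|u_\mu^\pm\|_2^2\,d\mu=1,\qquad\int\|U_\mu^\pm-u_\mu^\pm\|_2^2\,d\mu\le\frac1{100}.
$$
Hence $\Phi(\mu)=|\langle e^{-iT_0A}U_\mu^-,U_\mu^+\rangle|$ has integral at least $3/4$. By \eqref{e5.8} and \eqref{e5.9}, $\Phi(\mu)\le C\rho(1+\rho|\mu|)^{-2}$. So for a large constant $K$,
$$
\int_{|\mu|\le K/\rho}\Phi(\mu)\,d\mu\ge\frac12 .
$$
On the other hand,
$$
(A-\mu)U_\mu^-=-\int e^{i\mu t}\big(i\zeta'(t)U(t^-+t)+\zeta(t)\,\cS U(t^-+t)\big)\,dt .
$$
By Step 1 and Plancherel's theorem,
$$
\int_{|\mu|\le K/\rho}\big(\rho+\|(A-\mu)U_\mu^-\|_2^2\big)\,d\mu\le C .
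$$
Comparing the last two integral bounds, we find $\mu$ with $|\mu|\le K\lambda^{1/3}$ and
$$
\rho+\|(A-\mu)U_\mu^-\|_2^2\le C\Phi(\mu)\le C'\rho .
$$
Put $f^\pm=\rho^{-1/2}U_\mu^\pm$, $\lambda'=(\lambda^2+2\lambda\mu)^{1/2}$ and $T=T_0\lambda'/\lambda$. Since $A-\mu=(\lambda'/\lambda)A_{\lambda'}$, the first two assertions of the proposition follow. The other two follow from \eqref{e5.8} and \eqref{e5.9}.
\epf

\section{Applications}

\subsection{Analytic domains with the largest index}

We now show that the hypothesis of Theorem \ref{th3.2} can be met.

\begin{prop}\label{prop6.1}
There is a bounded simply connected domain with real analytic boundary which has an inflection point of order one satisfying $(T)$. Moreover, $\Gamma$ converges to a periodic trajectory with two reflections.
\end{prop}

\pf{Proof}
We first construct a smooth example. Let $C_\pm$ be the unit circles centred at $(0,\pm2)$. The segment between the points $(0,\pm1)$ is a periodic trajectory. Consider the map which reflects a nearby upward line first in $C_+$ and then in $C_-$. By the mirror equation, as in \eqref{e2.3}, its differential at the fixed point has positive entries and determinant one. The fixed point is therefore hyperbolic and has a stable curve $\mathcal W$.

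Choose a line in $\mathcal W$ close to the fixed point but different from it. It gives a broken line $P_0P_1P_2\cdots$, with $P_{2j}\in C_-$ and $P_{2j+1}\in C_+$, which converges to the segment. A reflection at a point with abscissa $X_1$ changes the horizontal velocity by a quantity with the sign of $X_1$. Convergence is thus possible only if $X_1\dot X_1<0$ at all times. By symmetry we may suppose that $X_1$ is negative and increasing. In particular the broken line is a graph over an interval.

Keep an arc of $C_+$ which extends slightly beyond $P_1$ and $(0,1)$. Keep an arc of $C_-$ which extends slightly beyond $P_2$ and $(0,-1)$ and does not contain $P_0$. Take positively oriented Cartesian coordinates $(\xi_1,\xi_2)$ at $O=P_0$, with the first axis pointing to $P_1$, and draw a short arc of the cubic $\xi_2=-\xi_1^3$ through $O$.

Join the forward end of the cubic to the left end of the lower arc, staying below the broken line. Join the right ends of the two circular arcs within $\{X_1>0\}$. Join the left end of the upper arc to the backward end of the cubic, passing to the left of the broken line. This gives a smooth Jordan curve for which $O$ is an inflection point of order one satisfying $(T)$.

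Now rotate the cubic arc about $O$ through a small angle $\omega$, where $|\omega|\le\omega_1$, and adjust the joining arcs. We get a smooth family of embeddings $\gamma_\omega:\R/2\pi\mathbb Z\to\R^2$. Their inflection tangents run through the pencil of lines at $O$. The tangent vector of this pencil is expanded by the successive reflections, because $E_j\to\infty$, whereas tangent vectors of $\mathcal W$ are contracted. So the pencil crosses $\mathcal W$ transversally at $\omega=0$.

Replace each $\gamma_\omega$ by the partial sum of its Fourier series of one large order. These are real analytic embeddings, close to $\gamma_\omega$ in $C^\infty$ uniformly in $\omega$. Simple zeros of the curvature persist and vary continuously under such perturbations. So do hyperbolic fixed points and compact arcs of their stable curves \cite[Chapter 2]{PM}. Hence the new inflection tangents for $\omega=\pm\omega_1$ lie on opposite sides of the corresponding stable curves. For some intermediate $\omega$ the tangent lies on the stable curve.

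If $\omega_1$ and the perturbation are small, the resulting trajectory stays close to the original broken line. It has only transversal dispersing reflections, and it converges to the perturbed periodic trajectory. Thus $(T)$ holds.
\epf

\subsection{Non-convex domains}

By the Carleson--Sj\"olin theorem, Bochner--Riesz means of every positive order are bounded on $L^p(\R^2)$ for $4/3\le p\le4$. The corresponding statement for domains fails in great generality.

\begin{prop}\label{prop6.2}
Let $\Omega\subset\R^2$ be a bounded simply connected domain with real analytic boundary. If $\Omega$ is not convex, then $\delta_L(p)>\nu/6$ for every $p\ne2$. In particular, the means of order $1/24$ are not uniformly bounded on $L^4(\Omega)$.
\end{prop}

\pf{Proof}
The total curvature of $\partial\Omega$ is $2\pi$, and a Jordan curve with $\kappa\ge0$ is convex. So $\kappa$ changes sign. Being analytic, it has a zero of finite odd order $k$. Apply Theorem \ref{th3.3} and note that $(k+3)/(6k+9)>1/6$.
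\epf

\subsection{Manifolds with boundary}

In dimension $n$, gallery modes force the spectral cluster exponent to be at least $(3n-2)\nu/6$, see \cite{SS}. The same number is an obstruction to summability. Here we prove only the lower bound.

\begin{prop}\label{prop6.3}
For every $n\ge3$ there is a compact $n$-dimensional Riemannian manifold with smooth boundary whose Dirichlet Laplacian $\widetilde L$ satisfies
$$
\delta_{\widetilde L}(p)\ge\frac{3n-2}{6}\,\nu,\qquad1\le p\le\infty .
$$
This exceeds $\max\{n\nu-1/2,0\}$ when $2<\max\{p,p'\}<(6n+4)/(3n-4)$.
\end{prop}

\pf{Proof}
We may assume $p\le2$. Let $\Omega$ be the domain of Proposition \ref{prop6.1}, normalised by \eqref{e2.2}. The number $E_j$ is the first component of the image of $(1,2/d_0)$ under $DB_{j-1}(0)\cdots DB_0(0)$. These matrices converge to a sequence of period two with positive entries. By the Perron--Frobenius theorem, $t_j^{-1}\log E_j$ tends to a limit $\omega_0>0$. Put $\omega=5\omega_0/4$ and $d=n-2$.

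Let $b$ be a smooth positive function on the flat torus $\mathbb T^d$ with $b(z)=1-\omega^2|z|^2$ near $0$. Give $\overline\Omega\times\mathbb T^d$ the metric $b^{-1}|dX|^2+|dz|^2$. Conjugation by $b^{1/2}$ does not affect $L^p$ boundedness. It turns the Dirichlet Laplacian into
$$
\widetilde L=bL-\Delta_z+V(z)
$$
on $L^2(dX\,dz)$, where $V$ is smooth. Hence
$$
\widetilde A_\lambda=A_\lambda+Z+(b-1)A_\lambda+\frac V{2\lambda},\qquad
Z=-\frac{\Delta_z}{2\lambda}+\frac\lambda2(b-1).
$$

Fix a small $\epsilon>0$ and apply Proposition \ref{prop4.2} with $\theta E_N\approx\lambda^{-\epsilon}$. We write $\lambda$ for $\lambda'$. Since $k=1$, we have $\omega_0T=(2/5-\epsilon+o(1))\log\lambda$. Put $Y(t)=\cosh\omega t+i\sinh\omega t$ and
$$
G_t(z)=(\lambda\omega/\pi)^{d/4}\,Y(t)^{-d/2}\exp\Big(\frac{i\lambda Y'(t)|z|^2}{2Y(t)}\Big).
$$
Then $i\partial_tG_t=ZG_t$ near $z=0$. The function $|G_t|$ is an $L^2$ normalised Gaussian of width comparable to $\lambda^{-1/2}e^{\omega t}$. At $t=T$ this width is $\lambda^{-5\epsilon/4+o(1)}$. We may therefore multiply $G_t$ by a fixed cut-off near $0$, with errors $O(\lambda^{-\infty})$ for $0\le t\le T$.

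Since $\|A_\lambda f^-\|_2\le C$ and $\|(b-1)G_t\|_2\le C\lambda^{-2\epsilon}$, Duhamel's formula gives
$$
\big\|e^{-iT\widetilde A_\lambda}(f^-\otimes G_0)-(e^{-iTA_\lambda}f^-)\otimes G_T\big\|_2=o(1).
$$
Also $\|ZG_0\|_2\le C$, so $\|\widetilde A_\lambda(f^-\otimes G_0)\|_2\le C$. Finally
$$
\|f^-\otimes G_0\|_p\le C\lambda^{-2\nu/3-d\nu/2},\qquad\|f^+\otimes G_T\|_{p'}\le C\lambda^{n\epsilon}.
$$
Apply Lemma \ref{le4.1} to $\widetilde L$ and let $\epsilon\to0$.
\epf

\end{document}
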